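\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[a4paper,textwidth=170mm,textheight=229mm,centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=1pt,topsep=3pt}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}

\title[On the unirationality of rationally connected varieties]{On the unirationality of rationally connected varieties:\\ rational families of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

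\begin{document}
\begin{abstract}
We prove that a rationally connected complex variety is unirational if it is connected by a rational family of curves of genus at most one. This gives, in every dimension $n\geq3$, families of prime Fano manifolds of index one whose smooth members are all unirational. We further prove that a rationally connected variety whose surface sections are not of general type is unirational, except possibly when it is birational to a sextic double space, a quartic hypersurface, or a double Veronese cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Every unirational variety is rationally connected. The converse holds for complex curves and surfaces, but it is expected to fail from dimension three on, for instance for general Fano hypersurfaces of index one \cite{BS08} and for conic bundles with large discriminant \cite{DJR26}.\footnote{An equivalence of the two notions is claimed in the preprint \cite{Mag26}. We do not use it and, like the later paper \cite{DJR26}, we treat the problem as open.} However, index one is not in itself an obstruction. Enriques \cite{Enr12} parametrised the intersection of a quadric and a cubic in $\PP^5$, a threefold on which a pencil of plane cubics passes through each point.

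In this paper we work over $\CC$ and turn this feature into a unirationality criterion. We apply it to two classes of varieties of arbitrary dimension: Fano manifolds whose anticanonical bundle is the determinant of a suitable vector bundle, and rationally connected varieties whose surface sections are not of general type.

We need three definitions. A \emph{rational family of curves} on a variety $X$ consists of a unirational variety $T$ and a dominant map $\theta:X\times T\dto M$ whose general fiber is an irreducible curve not contracted by the projection $p:X\times T\to X$. Its \emph{genus} is the geometric genus of this curve. We may replace $X\times T$ by any variety birational to it over $X$. A rational map $\psi$ on $X$ is \emph{invariant} if $\psi\circ p$ is constant on the general fiber of $\theta$. The family is \emph{connecting} if every invariant map is constant.

Let $\dim X=n\geq3$, and let $\varphi:X\dto\PP^N$ be generically finite onto its image. On a smooth projective model where $\varphi$ is a morphism, the preimage of a general linear space of codimension $n-2$ is a smooth irreducible surface. We call it a \emph{surface section} of $(X,\varphi)$, and define \emph{curve sections} similarly.

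Finally, a \emph{Mukai variety} is a projective variety $Y$ of dimension $n\geq3$ with canonical Gorenstein singularities, together with an ample base-point-free Cartier divisor $L$ such that $-K_Y\sim(n-2)L$. Its \emph{genus} $g$ is given by $L^n=2g-2$. We call it \emph{exceptional} in the following three cases:
\begin{equation}\label{eq:exceptional}
\begin{array}{c|c|l}
g&h^0(Y,L)&\text{morphism defined by }|L|\\ \hline
2&n+1&\text{double cover of $\PP^n$ branched along a sextic}\\
3&n+2&\text{embedding as a quartic hypersurface}\\
5&n+4&\text{double cover of a cone over the Veronese surface}
\end{array}
\end{equation}

\begin{thm}\label{thm:main}
Let $X$ be a rationally connected projective variety of dimension $n\geq3$. If $X$ has a connecting rational family of curves of genus at most one, then $X$ is unirational. Moreover:
\begin{enumerate}
\item Suppose that $X$ is a Fano manifold of Picard number one, with a globally generated vector bundle $E$ of rank $n-1$ such that $\det E\simeq\omega_X^{-1}$ and $c_{n-1}(E)\ne0$. Then $X$ is unirational. In particular, every smooth complete intersection of $n-2$ hypersurfaces of degrees $(1,\ldots,1,3)$ or $(1,\ldots,1,2,2)$ in $\Gr(2,n+1)$ is a unirational prime Fano $n$-fold of index one.
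\item If $X$ is a Mukai variety that is not exceptional, then $X$ is unirational.
\item Suppose that a surface section $S$ of some generically finite map $\varphi:X\dto\PP^N$ is not of general type. Then $X$ is unirational, except possibly when $S$ is birational to a K3 surface, $X$ is birational to an exceptional Mukai variety $(Y,L)$, and $\varphi$ is given by a subsystem of $|L|$.
\end{enumerate}
\end{thm}

Part (i) concerns every smooth member of the families, and part (iii) has no hypothesis on singularities. For an embedded variety, the only possible exceptions in (iii) are quartic hypersurfaces. We do not decide whether the varieties in \eqref{eq:exceptional} are unirational. They include the quartic threefold and the sextic double solid, for which we refer to \cite{Mas26}.

The criterion rests on the residuation map of a curve of genus one. This map underlies the construction of Enriques and that of Roth and Iskovskikh for the double quadric threefold; see \cite[Section~10.1]{IP99}. Massarenti \cite{Mas26} interprets the latter through the relative Abel--Jacobi map of \cite{CLOP26}. We iterate the map while changing the curve at each step. The resulting orbits are the fibers of a rational map, and we show that its base has dimension at most one. A rational curve in $X$ is then a multisection, and this gives the parametrisation. For $n=3$, the cubic sections in (i) are Enriques' threefolds. The other index-one series formed by linear sections of Grassmannians of lines is studied in \cite{BCV26}.

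Several special cases of (ii) are known. Smooth Fano threefolds and smooth intersections of three quadrics are classical, and we use these cases. Hyperelliptic and trigonal threefolds are treated in \cite[Remark~1.13]{PCS05}, and rationality criteria for singular Fano threefolds are given in \cite{Pro04,Cil23}. Like these authors, we lower the genus by projection.

For (iii), Mella \cite{Mel02} and Andreatta \cite{And13} study the pairs $(X,H)$ for which $K_X+(n-2)H$ is not pseudoeffective, and Alexeev \cite{Ale94} constructs Gorenstein models from anticanonical systems. We use their method for sections of Kodaira dimension zero. In Kodaira dimension $-\infty$ or $1$ we use instead a pencil defined on the generic surface section.

\subsection*{Structure of the paper.} Section~\ref{sec:families} contains the criterion, and Section~\ref{sec:bundles} applies it to vector bundles. Section~\ref{sec:pencils} treats surface sections of Kodaira dimension $-\infty$ and $1$. Section~\ref{sec:models} reduces the case of Kodaira dimension zero to Mukai varieties. These are studied in Section~\ref{sec:mukai}, where we complete the proof and draw some consequences.

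\section{Rational families of curves}\label{sec:families}

We first study the orbits of a rational family of self-maps, and then produce such a family from curves of genus at most one. Throughout this section $X$ is smooth and projective of dimension $n$. The stabilisation argument below is modelled on the construction of quotients by chains of curves \cite[Section~IV.4]{Kol96}.

\begin{Lemma}\label{lem:orbits}
Let $T$ be unirational and let $\mu:X\times T\dto X$ be dominant. There are a dominant map $\pi:X\dto Z$ with irreducible general fiber, a dominant map $\gamma:Z\dto Z$, and a dense open set $X^\circ\subset X$ with the following properties.
\begin{enumerate}
\item $\pi(\mu(x,t))=\gamma(\pi(x))$ for general $(x,t)$.
\item If a unirational subvariety of $X$ meets $X^\circ$ and dominates $Z$, then $X$ is unirational.
\end{enumerate}
In particular, $X$ is unirational if it is rationally connected and $\dim Z\leq1$.
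\end{Lemma}
\begin{proof}
We may precompose $\mu$ with a dominant map $X\times T'\dto X\times T$ over $X$. Thus we may take $T=\mathbb A^r$. We may also assume that $\mu_t=\mu(\,\cdot\,,t)$ is dominant for general $t$. Indeed, choose a generically finite map $\xi:X\dto\mathbb A^n$ and replace $\mu$ by
$$
(x,t,A)\longmapsto\mu\bigl(x,t+A\xi(x)\bigr),
$$
where $A$ is an $r\times n$ matrix. At a general point the kernel of $d\mu$ has dimension $r$, so it is complementary to the graph of a general linear map $T_xX\to\CC^r$. This gives the required dominance.

Set $\mu^k(x,t_1,\ldots,t_k)=\mu_{t_k}\circ\cdots\circ\mu_{t_1}(x)$. For general $x$, let $O_k(x)$ be the closure of $\mu^k(\{x\}\times T^k)$. It is irreducible, of some dimension $d_k$. Since $\mu^k$ is dominant, a general point $y\in O_k(x)$ is a general point of $X$, and $O_j(y)\subset O_{k+j}(x)$. Moreover, $\mu_t$ is \'etale at $y$ for general $t$, so $d_{k+1}\geq d_k$. Fix $k$ for which $d=d_k$ is maximal. Comparing dimensions gives
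$$
O_k(y)=O_{2k}(x),\qquad O_k(\mu_t(x))=O_{k+1}(x)
$$
for general $x\in X$, $y\in O_k(x)$ and $t\in T$.

Consider the rational map $y\mapsto[O_k(y)]$ to the Hilbert scheme of $X$. Its image has dimension at least $n-d$, since the varieties $O_k(y)$ cover a dense subset of $X$. By the first equality, it is constant on $O_k(x)$. Hence its general fiber has dimension $d$, and $O_k(x)$ is a general fiber of its Stein factorization $\pi:X\dto Z$. By the second equality, $O_{k+1}(x)$ is also a fiber of $\pi$. Thus $\pi\circ\mu$ is constant on $O_k(x)\times T$. This defines $\gamma$ and proves (i). The map $\gamma$ is dominant because $\pi\circ\mu$ is.

Let $X^\circ$ be a dense open set of points $x$ for which $O_k(x)$ is the fiber over $\gamma^k(\pi(x))$. If $R$ meets $X^\circ$ and dominates $Z$, then $\mu^k:R\times T^k\dto X$ is dominant. This proves (ii). For the last assertion, take for $R$ a rational curve through two general points.
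\end{proof}

Let $C$ be a smooth projective curve of genus one over a field of characteristic zero, and let $D$ be a divisor of degree $e\geq3$ on $C$. The relation
\begin{equation}\label{eq:residuation}
m(x)+(e-1)x\sim D
\end{equation}
defines a morphism $m:C\to C$ over the ground field. Geometrically, $m$ is multiplication by $1-e$ followed by a translation. It is therefore \'etale of degree $(e-1)^2\geq4$, and only countably many geometric points have finite orbit.

\begin{Proposition}\label{prop:quotient}
Suppose that $X$ has a rational family of curves of genus at most one. There are maps $\pi:X\dto Z$ and $\gamma:Z\dto Z$ as in Lemma~\ref{lem:orbits} such that one of the following holds.
\begin{enumerate}
\item The map $\pi$ is invariant.
\item The family has genus one, and there is a dominant map $\beta:Z\dto B$, whose general fiber is an irreducible curve, such that $\beta\circ\pi$ is invariant. A general curve $C$ of the family dominates a fiber of $\beta$, and $\pi\circ m=\gamma\circ\pi$ on $C$ for a map $m$ as in \eqref{eq:residuation}.
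\end{enumerate}
\end{Proposition}
\begin{proof}
Write $U=X\times T$, and let $C_u$ be the fiber of $\theta$ through a general point $u\in U$. Suppose first that the genus is zero. The generic fiber of $\theta$ has a tautological point over $\CC(U)$. Hence there is a map $\nu:U\times\PP^1\dto U$ such that $\nu(u,\,\cdot\,)$ parametrises $C_u$. Apply Lemma~\ref{lem:orbits} to $\mu=p\circ\nu$, with parameter space $T\times\PP^1$. Since $\pi\circ\mu$ does not depend on the point of $\PP^1$, the map $\pi$ is invariant.

Suppose that the genus is one. A divisor on the generic fiber of $\theta$ gives, by \eqref{eq:residuation}, a dominant map $m:U\dto U$ over $M$. Apply Lemma~\ref{lem:orbits} to $\mu=p\circ m$. With $\rho=\pi\circ p$, we obtain $\rho\circ m=\gamma\circ\rho$.

Assume that $\pi$ is not invariant, so that the closure $c_u$ of $\rho(C_u)$ is a curve. For very general $u$, the points $m^j(u)$ form an infinite subset of $C_u$, and $\rho(m^j(u))=\gamma^j(\rho(u))$. Thus $c_u$ is the Zariski closure of the $\gamma$-orbit of $\rho(u)$, and depends only on $\rho(u)$. The map $u\mapsto[c_u]$ to the Hilbert scheme of a projective model of $Z$ therefore factors as $\beta\circ\rho$, for a dominant map $\beta:Z\dto B$. It is constant on $C_u$, so $\beta\circ\pi$ is invariant and $\beta$ contracts $c_u$. Conversely, a general point $z\in Z$ lies on the curve parametrised by $\beta(z)$. Hence the general fiber of $\beta$ is one of the curves $c_u$.
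\end{proof}

\begin{thm}\label{thm:criterion}
A rationally connected variety with a connecting rational family of curves of genus at most one is unirational.
\end{thm}
\begin{proof}
In case (i) of Proposition~\ref{prop:quotient} the variety $Z$ is a point, and in case (ii) the variety $B$ is a point. Thus $\dim Z\leq1$, and Lemma~\ref{lem:orbits} applies.
\end{proof}

\section{Fano manifolds of index one}\label{sec:bundles}

The zero loci of sections of a vector bundle form a rational family, since vanishing at a point is a linear condition. In Picard number one this family is always connecting.

\begin{Proposition}\label{prop:bundle}
Let $X$ be a Fano manifold of dimension $n\geq3$ and Picard number one. Let $E$ be a globally generated bundle of rank $n-1$ with $\det E\simeq\omega_X^{-1}$ and $c_{n-1}(E)\ne0$. Then $X$ is unirational.
\end{Proposition}
\begin{proof}
Set $V=H^0(X,E)$ and
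$$
U=\{(x,[s])\in X\times\PP(V):s(x)=0\}.
$$
The projection $p:U\to X$ is the projectivization of the kernel of $V\otimes\OO_X\to E$. It is Zariski locally trivial, and $\dim U=\dim\PP(V)+1$. Since $c_{n-1}(E)\ne0$, every section has a zero, so $U\to\PP(V)$ is surjective. Its general fiber is a smooth curve, with trivial canonical bundle by adjunction. The Stein factorization $\theta:U\to M$ is therefore a rational family of curves of genus one.

Suppose that $f$ is a nonconstant invariant rational function, and write $f\circ p=h\circ\theta$. Let $D$ be the closure of a component of a general level set of $f$. The divisor $p^{-1}(D)$ is irreducible, and $\theta$ maps it into the closure of a level set of $h$. Since $\theta$ is a morphism, its general fiber $C$ is disjoint from $p^{-1}(D)$. Thus the complete curve $p(C)$ misses the ample divisor $D$, a contradiction. The family is connecting, and Theorem~\ref{thm:criterion} applies.
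\end{proof}

\begin{Corollary}\label{cor:grassmannian}
Every smooth complete intersection in the following table is a unirational Fano manifold of Picard number one and index one. Exponents denote repeated degrees.
$$
\begin{array}{c|c|c}
\text{ambient variety}&\text{degrees}&\text{dimension}\\ \hline
\Gr(2,n+1)&(1^{n-3},3)&n\geq3\\
\Gr(2,n+1)&(1^{n-4},2,2)&n\geq4\\
\LG(3,6)&(1,2)&4\\
\Gr(3,6)&(1^5)&4
\end{array}
$$
\end{Corollary}
\begin{proof}
The Lefschetz theorem and adjunction show that the Picard group is generated by $\OO(1)=\omega^{-1}$. Let $E$ be the restriction of the universal quotient bundle. It is globally generated, its determinant is $\OO(1)$, and its rank is one less than the dimension. On the ambient variety, a general section vanishes on $\PP^{n-1}$ in the first two rows, on a quadric threefold in the third, and on $\Gr(2,5)$ in the fourth. Hence the top Chern class of $E$ has degree $3,4,4,5$, respectively. Apply Proposition~\ref{prop:bundle}.
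\end{proof}

\section{Pencils on surface sections}\label{sec:pencils}

In this section and the next, $X$ is a smooth projective rationally connected variety of dimension $n\geq3$, and $\varphi:X\to\PP^N$ is a morphism that is generically finite onto its image. Let $G$ be the Grassmannian of linear spaces of codimension $n-2$ in $\PP^N$. We write $S$ for a general surface section, and $S_\eta$ for the generic one, which is defined over $k=\CC(G)$.

A pencil on $S_\eta$ gives a rational family of curves on $X$. This family need not be connecting, and the following lemma handles that possibility.

\begin{Lemma}\label{lem:branch}
Let $F$ be a smooth projective variety of dimension at least two with a generically finite morphism to a projective space. Let $\pi:F\to c$ be a morphism onto a smooth curve, with irreducible general fiber. Suppose that a countable set $P\subset c$ contains the branch points of $\pi|_C$ for every general curve section $C$ of $F$. Then $\pi|_C$ has degree one.
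\end{Lemma}
\begin{proof}
By Bertini's theorem, we may cut with general hyperplanes and assume that $F$ is a surface. Choose a very general pencil of curve sections. Its base scheme is nonempty, reduced, and disjoint from $\pi^{-1}(P)$. Blowing it up gives a generically finite morphism $\widetilde F\to c\times\PP^1$ of degree $\deg\pi|_C$.

The image of the locus where this morphism is not \'etale is closed. It lies in the union of $P\times\PP^1$ and finitely many curves $c\times\{\lambda\}$. Hence the morphism is finite \'etale over $(c\setminus P_0)\times V$, where $P_0\subset P$ is finite and $V\subset\PP^1$ is a dense open set. The induced coverings of $\{z\}\times V$, for $z\notin P_0$, are all topologically isomorphic. For general $z$ the covering is connected, since $\pi^{-1}(z)$ is irreducible. If $z$ is the image of a base point, the exceptional curve gives it a section. Thus its degree is one.
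\end{proof}

\begin{Proposition}\label{prop:pencil}
Suppose that $S_\eta$ has a dominant rational map over $k$ to a curve, whose generic fiber is geometrically irreducible of geometric genus at most one. Then $X$ is unirational.
\end{Proposition}
\begin{proof}
The variety $\{(x,\Lambda)\in X\times G:\varphi(x)\in\Lambda\}$ is a Zariski locally trivial Grassmann bundle over $X$, and its generic fiber over $G$ is $S_\eta$. The given map thus defines a rational family of curves on $X$. Apply Proposition~\ref{prop:quotient}.

A general surface section through a general point has a general tangent plane there. Its image under a dominant map from $X$ to a variety of dimension $b$ therefore has dimension $\min(2,b)$. An invariant map contracts the curves of the pencil on $S$, so its image has dimension at most one. By Lemma~\ref{lem:orbits}, we are done unless case (ii) of Proposition~\ref{prop:quotient} holds with $\dim B=1$ and $\dim Z=2$.

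In that case, choose smooth projective models on which $\pi$ and $\beta$ are morphisms. Let $c$ be a general fiber of $\beta$ and set $F=\pi^{-1}(c)$. The variety $F$ is smooth and irreducible, and $\varphi$ is generically finite on it. For general $S$, the curve $C=S\cap F$ is smooth and irreducible. It is a general fiber of $S\to B$, and hence a curve of the family. Thus $\gamma$ induces a self-map $\gamma_c$ of $c$, independent of $S$, with $\pi\circ m=\gamma_c\circ\pi$ on $C$.

Let $P\subset c$ be the countable set of critical values of the iterates of $\gamma_c$. Suppose that $\pi|_C$ is ramified at a point $y$ with $\pi(y)\notin P$. The identity $\pi\circ m^j=\gamma_c^j\circ\pi$ shows that $\pi|_C$ is ramified at every point of $m^{-j}(y)$. This set has at least $4^j$ elements for every $j$, which is impossible. By Lemma~\ref{lem:branch}, $\pi|_C$ has degree one.

Hence $S\to Z$ is birational. The surface $Z$ is rationally connected, so $S$ is rational. A general $S$ meets $X^\circ$, and Lemma~\ref{lem:orbits}(ii) applies.
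\end{proof}

\begin{Corollary}\label{cor:kodaira}
If $\kappa(S)=-\infty$ or $\kappa(S)=1$, then $X$ is unirational.
\end{Corollary}
\begin{proof}
If $\kappa(S)=1$, the pluricanonical fibration of $S_\eta$ is defined over $k$ and has fibers of genus one. Suppose that $\kappa(S)=-\infty$. Kawamata--Viehweg vanishing gives $h^1(\OO_S)=h^1(\OO_X)=0$, so $S_\eta$ is geometrically rational. By \cite[Theorem~1]{Isk79}, it is birational over $k$ to a conic bundle or to a del Pezzo surface. Take the conic bundle in the first case and a general anticanonical pencil in the second. In each case Proposition~\ref{prop:pencil} applies.
\end{proof}

\section{Mukai models}\label{sec:models}

We now consider sections of Kodaira dimension zero. The reduction in this section follows \cite{Ale94,Mel02,And13}; we give the proofs because we need to keep track of the surface section.

Let $V$ be a normal variety and $\HH\subset|H|$ a linear system without fixed components, with $K_V$ and $H$ both $\QQ$-Cartier. Let $f:\widetilde V\to V$ be a log resolution on which the strict transform $\widetilde H$ of $\HH$ is free. The pair $(V,a\HH)$ is \emph{terminal} if every exceptional divisor has positive coefficient in
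\begin{equation}\label{eq:discrepancy}
K_{\widetilde V}+a\widetilde H=f^*(K_V+aH)+\sum a_iE_i.
\end{equation}

\begin{Lemma}\label{lem:terminal}
Let $V$ be projective of dimension $d\geq2$. Suppose that $(V,(d-2)\HH)$ is terminal and that $\HH$ defines a generically finite map. Then $\HH$ has finite base locus, and $d-2$ general members meet in a smooth irreducible surface contained in the smooth locus of $V$. In particular, $H$ is Cartier, nef and big.
\end{Lemma}
\begin{proof}
The variety $V$ is terminal, and hence smooth in codimension two. This settles the case $d=2$. Let $d\geq3$. Blowing up a codimension-two component of the base locus would give a coefficient at most $1-(d-2)\leq0$ in \eqref{eq:discrepancy}. Thus $\HH$ restricts without fixed components to a general member $W$, which is irreducible by Bertini's theorem. The pair $(V,W)$ is purely log terminal, so $W$ is normal \cite[Proposition~5.51]{KM98}. Restricting \eqref{eq:discrepancy} to the strict transform of $W$ shows that $(W,(d-3)\HH|_W)$ is terminal. By induction, the base locus is finite, and the surface is smooth and lies in the smooth locus of $W$.

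It remains to show that $W$ is Cartier. This is clear outside the base locus. Let $r$ be the index of $W$ at a base point $x$, and take the local index-one cover. It is \'etale outside $x$ and has a single point over $x$. It is terminal, and hence Cohen--Macaulay. The preimage of $W$ is a Cartier divisor on it, of dimension at least two, so its punctured neighbourhood is connected. This neighbourhood is an \'etale cover of degree $r$ of a punctured neighbourhood of the smooth point $x\in W$, which is simply connected. Thus $r=1$.
\end{proof}

Let $\HH\subset|H|$ be the system defining $\varphi$. A suitable average of its general members is a big klt boundary that is $\QQ$-linearly equivalent to $(n-2)H$. By \cite{BCHM10}, a $(K_X+(n-2)H)$-minimal model program with scaling terminates, on a variety $X'$. Let $\HH'\subset|H'|$ be the strict transform of $\HH$, and set
$$
D=K_{X'}+(n-2)H'.
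$$
The pair $(X,(n-2)\HH)$ is terminal, and so is $(X',(n-2)\HH')$ by the negativity lemma. By Lemma~\ref{lem:terminal}, the strict transform $S'$ of $S$ is smooth, lies in the smooth locus of $X'$, and satisfies $K_{S'}=D|_{S'}$.

\begin{Lemma}\label{lem:semiample}
If $\kappa(S)\geq0$, then $D$ is semiample and $S'$ is the minimal model of $S$.
\end{Lemma}
\begin{proof}
If $D$ is nef, both assertions follow from the base-point-free theorem and $K_{S'}=D|_{S'}$. Otherwise $X'$ is a Mori fiber space, with $-D$ and $H'$ ample on the general fiber $F$. Set $d=\dim F$. If $d\geq n-1$, then $S'$ is covered by curves on which $K_{S'}$ is negative, a contradiction.

Suppose that $d\leq n-2$. By Kawamata--Viehweg vanishing, $\chi(K_F+tH')=h^0(K_F+tH')=0$ for $1\leq t\leq n-2$. Hence $d=n-2$ and
$$
\chi(K_F+tH')=\frac{(H'|_F)^d}{d!}(t-1)\cdots(t-d).
$$
Since $\chi(K_F)=(-1)^d$, we get $(H'|_F)^d=1$. Thus $S'$ is birational to the base, which is a rationally connected surface. This again contradicts $\kappa(S)\geq0$.
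\end{proof}

\begin{Proposition}\label{prop:model}
Suppose that $\kappa(S)=0$, and let $M$ be the class on $S'$ of the image of a curve section of $S$. There are a Mukai variety $(Y,L)$ and a generically finite dominant map $\sigma:Y\dto X$ such that $\varphi\circ\sigma$ is given by a subsystem of $|L|$. Moreover, one of the following holds.
\begin{enumerate}
\item The surface $S'$ is a K3 surface, $\sigma$ is birational, and $L^n=M^2$.
\item The surface $S'$ is an Enriques surface, $\sigma$ has degree two, and $Y$ is not exceptional.
\end{enumerate}
\end{Proposition}
\begin{proof}
We have $M=H'|_{S'}$ and $D\cdot H'^{\,n-1}=K_{S'}\cdot M=0$. Since $D$ is semiample and $H'$ is nef and big, $D$ is a torsion divisor class, of some order $r$. Let $Y'\to X'$ be the associated cyclic cover, and let $L'$ be the pullback of $H'$. The cover is \'etale over the smooth locus. Hence $Y'$ is terminal and $-K_{Y'}\sim(n-2)L'$. Kawamata--Viehweg vanishing gives
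\begin{equation}\label{eq:vanishing}
H^i(Y',jL')=0\qquad\text{for }0<i<n\text{ and all }j\in\mathbb Z.
\end{equation}

The preimage $S''$ of $S'$ is \'etale over $S'$ and has trivial canonical class. By \eqref{eq:vanishing}, it is connected and regular, and $|L'|$ restricts to a complete linear system on it. Thus $S''$ is a K3 surface. The restricted system has no fixed component, so it is base-point-free \cite[Corollary~3.2]{SD74}. Hence $|L'|$ is base-point-free. The Stein factorization of the morphism it defines is a crepant birational contraction onto a Mukai variety $(Y,L)$, with $L^n=rM^2$. Since $2=r\chi(\OO_{S'})$, either $r=1$ and (i) holds, or $r=2$ and $S'$ is an Enriques surface.

Let $r=2$. The system $|M|$ defines a generically finite map, so $3\leq h^0(M)=M^2/2+1$. Thus $Y$ has genus $g=M^2+1\geq5$. Suppose that $Y$ is a double Veronese cone. Then the class of $L'$ is divisible by two on a general surface section of $Y'$, and by deformation also on $S''$. Its half has square $2$ and is invariant under the covering involution. This is impossible, because the invariant lattice of that involution is $U(2)\oplus E_8(-2)$ \cite[Section~VIII.19]{BHPV04}, in which all squares are divisible by four.
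\end{proof}

\section{Unirationality of Mukai varieties}\label{sec:mukai}

Let $(Y,L)$ be a Mukai variety of genus $g$. It is rationally connected \cite{Zha06}. A general surface section is a K3 surface with Du Val singularities, and a general curve section $C$ is smooth with $L|_C\sim K_C$. By the vanishing \eqref{eq:vanishing}, which holds on $Y$ for the same reason, the canonical ring of $C$ is the quotient of the section ring of $L$ by a regular sequence of linear forms. In particular $h^0(L)=g+n-1$, and the two rings have relations in the same degrees.

The theorems of Noether and Petri \cite[Chapter~III]{ACGH85} now give the following alternatives. If $C$ is hyperelliptic, then $Y$ is a double cover of a variety of minimal degree. This variety is $\PP^n$, a quadric, a rational normal scroll, or a cone over the Veronese surface \cite{EH87}. If $C$ is not hyperelliptic, then $L$ is very ample. In that case $Y$ is a quartic for $g=3$ and the intersection of a quadric and a cubic for $g=4$. For $g\geq5$ it is cut out by quadrics, unless $C$ is trigonal or a plane quintic.

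\subsection*{Varieties not cut out by quadrics}

\begin{Lemma}\label{lem:scroll}
Suppose that a rational map $Y\dto\PP^1$ has degree $e>0$ on a general curve section, and that $e^2<4g-4$. Then $Y$ is unirational.
\end{Lemma}
\begin{proof}
On the minimal resolution of a general surface section, let $E$ be a moving component of a general fiber. The Hodge index theorem gives $E^2\leq e^2/(2g-2)<2$. Hence $E$ has arithmetic genus at most one. Apply Proposition~\ref{prop:pencil} to a resolution of $Y$, using the Stein factorization of the map on the generic surface section.
\end{proof}

\begin{Proposition}\label{prop:quadric}
If $|L|$ defines a double cover of a quadric $Q$, or embeds $Y$ as the intersection of a quadric $Q$ and a cubic, then $Y$ is unirational.
\end{Proposition}
\begin{proof}
If $Q$ has rank at most four, a ruling of $Q$ satisfies Lemma~\ref{lem:scroll} with $(e,g)=(2,3)$ or $(3,4)$. Assume that the rank is at least five. An affine chart of $Q$ has the form $\{[1:v:q(v)]:v\in V\}$, where $q$ is a quadratic form of rank at least three on a vector space $V$. The cone $I=(q=0)$ is irreducible and spans $V$. If $W\subset V$ is totally isotropic, then $v+W$ is an open subset of a linear space in $Q$.

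Suppose that $Y$ is a double cover of $Q$. It is branched along a quartic section. For $y\in Y$ with image $\bar y$ and $[w]\in\PP(I)$, take the component through $y$ of the preimage of the line $\bar y+\CC w$. This is a rational family of genus at most one, with $T=\PP(I)$. At a general point its tangent directions span the tangent space. An invariant function thus has zero differential, and Theorem~\ref{thm:criterion} applies.

Suppose now that $Y$ is a cubic section of $Q$, and regard it as a hypersurface in $V$, where $\dim V=n+1$. Let $R$ be the radical of $q$. Choose a two-dimensional totally isotropic subspace $W_0$, with $W_0\cap R=0$ if $q$ has rank at least four, and with $\dim(W_0\cap R)=1$ if the rank is three. Let $T$ be its orbit under the identity component of the orthogonal group of $q$. Then $T$ is unirational. The group is transitive on $I\setminus R$, so the planes in $T$ cover a dense subset of $I$.

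For general $(y,W)\in Y\times T$, the plane $y+W$ is not contained in $Y$. Otherwise $Y$ would equal $y+I$ and would lie in a hyperplane. Thus $Y\cap(y+W)$ is a plane curve of degree at most three. Its components $C_{y,W}$ through $y$ form a rational family of genus at most one. We claim that it is connecting.

Let $f$ be a nonconstant invariant function, and let $F$ be the component of its level set through a general point $y$. The curves $C_{y,W}$ sweep out a subvariety $\Sigma\subset F\cap(y+I)$. Suppose that $\dim\Sigma\leq n-2$. If the curves were not lines, projection from $y$ would map $\Sigma$ onto $\PP(I)$, which has dimension $n-1$. So they are lines, and their directions form a subvariety of codimension at least two in $\PP(I)$. By Kleiman's transversality theorem, a general line $\PP(W)$ meets this subvariety only inside $\PP(R)$. Hence $q$ has rank three and $C_{y,W}=y+(W\cap R)$. The group is transitive on $\PP(R)$, so $Y$ contains $y+R$. Then $Y$ is fibered in linear spaces of dimension $n-2$ over a surface. This surface is rationally connected and birational to a general surface section, a contradiction.

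Therefore $\Sigma$ is dense in $F$, and $q(x-y)=0$ for all $x,y\in F$. So $F$ lies in a translate of a totally isotropic subspace. Such a subspace has dimension at most $n-1$, so $F$ is a linear space. A general surface section is then covered by lines, which is again impossible. This proves the claim, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{Proposition}\label{prop:trigonal}
If $g\geq5$, $L$ is very ample, and $Y$ is not cut out by quadrics, then $Y$ is unirational.
\end{Proposition}
\begin{proof}
The quadrics containing $Y$ restrict isomorphically to those containing $C$. The latter cut out a surface scroll whose lines are trisecant to $C$, or a Veronese surface on which $C$ is a plane quintic. Hence $Y$ is a divisor in a variety $W$ of minimal degree, having this surface as a general linear section. If $W$ is a scroll, apply Lemma~\ref{lem:scroll} with $e=3$.

Otherwise $W=\PP(1^3,2^{n-1})$, with coordinates $u$ of weight one and $z$ of weight two, and $Y$ has equation
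$$
\sum l_{ij}(u)z_iz_j+\sum c_i(u)z_i+f_5(u)=0,\qquad\deg l_{ij}=1,\quad\deg c_i=3.
$$
The projection $Y\dto\PP^2_u$ is dominant, since $Y$ cannot dominate the quintic $C$. Its fibers are hypersurfaces of degree at most two in linear spaces of dimension $n-1$. If the components of a general fiber were linear, a surface section would be birational to the rationally connected base of the Stein factorization. Thus the general fiber is an irreducible quadric, and is smooth in codimension one.

The points at infinity of the fibers form the divisor $\sum l_{ij}(u)z_iz_j=0$ in $\PP^2\times\PP^{n-2}$. Let $\Gamma$ be a component dominating $\PP^2$. Either $\Gamma$ has degree one in $u$, or it is the product of $\PP^2$ with a hyperplane or a quadric. In both cases it is rational. After base change to $\Gamma$, the generic quadric has a smooth rational point. The base change is therefore a rational variety dominating $Y$.
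\end{proof}

\subsection*{Intersections of quadrics}

The remaining varieties are handled by projection. The induction also uses the following known results on smooth varieties.

\begin{thm}\label{thm:classical}
The following statements hold.
\begin{enumerate}
\item A smooth Fano threefold with very ample anticanonical class and genus at least four is unirational \cite[Section~10.1 and Chapter~12]{IP99}.
\item A smooth complete intersection of three quadrics of dimension at least three is unirational \cite[Section~1.4]{Bea77}.
\item A Fano manifold of dimension $n$ on which every rational curve has anticanonical degree at least $n$ is a projective space or a quadric \cite{DH17}.
\end{enumerate}
\end{thm}

\begin{Proposition}\label{prop:very-ample}
If $L$ is very ample and $g\geq4$, then $Y$ is unirational.
\end{Proposition}
\begin{proof}
We use induction on $n+g$. By Propositions~\ref{prop:quadric} and~\ref{prop:trigonal}, we may assume that $g\geq5$ and that $Y$ is cut out by quadrics. If $Y$ is a cone, it is birational to $Y_0\times\PP^1$ for a general hyperplane section $Y_0$. Then $Y_0$ is rationally connected, so $n\geq4$, and induction applies to $Y_0$. Assume that $Y$ is not a cone.

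Suppose that $Y$ is smooth. Theorem~\ref{thm:classical} covers the cases $n=3$ and $g=5$. It also covers the case where $n\geq4$ and $Y$ contains no line, since every curve then has anticanonical degree at least $2(n-2)\geq n$. We may therefore choose a linear space $\Lambda\subset Y$ of one of two kinds: a singular point, or a line, where in the second case $Y$ is smooth and $g\geq6$.

Let $\psi$ be the projection from $\Lambda$. Since $Y$ is cut out by quadrics, the closures of its fibers are linear spaces. If $\Lambda$ is a point, $\psi$ is birational onto its image because $Y$ is not a cone. If $\Lambda$ is a line and the general fiber has positive dimension, then that fiber meets $\Lambda$. The exceptional divisor of the blow-up of $\Lambda$, which is rational, then dominates $\psi(Y)$. In this case $Y$ is birational to the product of $\psi(Y)$ with a projective space, and is unirational. Thus we may assume that $\psi$ is birational onto its image.

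Let $S_\Lambda$ be the intersection of $Y$ with $n-2$ general hyperplanes containing $\Lambda$. It is an irreducible Gorenstein surface with trivial dualizing sheaf, birational to a surface section of $(Y,\psi)$. Its singularities outside $\Lambda$ are isolated, and it is generically smooth along $\Lambda$ when $\Lambda$ is a line. Hence it is normal. On its minimal resolution $\widetilde S$ we have $K_{\widetilde S}\sim-\Delta$, with $\Delta$ effective. If $\Delta\ne0$, Corollary~\ref{cor:kodaira} applies. Otherwise $\widetilde S$ is a K3 surface, since it is regular as in the proof of that corollary. Proposition~\ref{prop:model} then gives a Mukai variety $(Y_1,L_1)$ birational to $Y$, of some genus $g_1$.

The system $|L_1|$ contains the birational system defining $\psi$. Thus $L_1$ is very ample, and comparing dimensions gives $g_1\geq g-1-\dim\Lambda\geq4$. The preimage of $\Lambda$ in $\widetilde S$ contains a curve; when $\Lambda$ is a point, this is because $S_\Lambda$ is singular there. The moving part $M$ of the hyperplanes through $\Lambda$ is therefore $L|_{\widetilde S}$ minus a nonzero effective divisor. Since $L$ is base-point-free,
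$$
g_1+1=\frac{M^2}{2}+2=h^0(\widetilde S,M)<h^0(\widetilde S,L)=g+1.
$$
By induction, $Y_1$ is unirational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Theorem~\ref{thm:criterion}. Part (i) follows from Proposition~\ref{prop:bundle} and Corollary~\ref{cor:grassmannian}. A Mukai variety that is not exceptional is a double cover of a scroll, a double cover of a quadric, or is embedded by $|L|$ with $g\geq4$. These cases are settled by Lemma~\ref{lem:scroll} with $e=2$, Proposition~\ref{prop:quadric}, and Proposition~\ref{prop:very-ample}, respectively. This proves (ii). Part (iii) follows from Corollary~\ref{cor:kodaira} if $\kappa(S)\ne0$, and from Proposition~\ref{prop:model} and part (ii) if $\kappa(S)=0$.
\end{proof}

\subsection*{Small degree and anticanonical systems}

\begin{Corollary}\label{cor:degree}
Let $X\subset\PP^N$ be a nondegenerate rationally connected variety of dimension at least three, degree $d$ and codimension $c$, whose curve sections have geometric genus $g$. Suppose that $X$ is not a quartic hypersurface. If $d\geq2g-2$, and in particular if $d\leq2c+2$, then $X$ is unirational.
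\end{Corollary}
\begin{proof}
Riemann--Roch and Clifford's theorem show that $d\leq2c+2$ implies $d\geq2g-2$. On a surface section we have $K_S\cdot H=2g-2-d\leq0$, so $S$ is not of general type. On a variety in \eqref{eq:exceptional}, a birational subsystem of $|L|$ has image $\PP^n$ or a quartic hypersurface. Apply Theorem~\ref{thm:main}(iii).
\end{proof}

\begin{Corollary}\label{cor:threefolds}
Let $X$ be a normal projective threefold.
\begin{enumerate}
\item Suppose that $X$ is rationally connected and that $|-K_X|$ defines a generically finite map. Then $X$ is unirational or birational to an exceptional Mukai threefold. If moreover $h^0(-K_X)\geq8$, then $X$ is unirational.
\item If $X\subset\PP^N$ is not a cone and its general hyperplane section is a smooth Enriques surface, then $X$ is unirational.
\end{enumerate}
\end{Corollary}
\begin{proof}
For (i), let $\widetilde X$ be a resolution on which the moving part $H$ of $|-K_X|$ is free. Pushing forward to $X$ shows that $h^0(j(K_{\widetilde X}+H))\leq1$ for all $j>0$. If the surface section were of general type, the divisor $D$ of Lemma~\ref{lem:semiample} would be semiample and numerically nontrivial, contradicting this bound. Now use Theorem~\ref{thm:main}(iii), noting that $h^0(L)\leq7$ for the threefolds in \eqref{eq:exceptional}.

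In (ii), $X$ is a Fano threefold with canonical singularities \cite{Che96}. It is rationally connected by \cite{Zha06}, and Theorem~\ref{thm:main}(iii) applies.
\end{proof}

\subsection*{Other ground fields}
The hypotheses and conclusions of Theorem~\ref{thm:main} are unchanged by extensions of algebraically closed fields, so the theorem holds over any algebraically closed field of characteristic zero. In particular, when one of the unirational varieties above is defined over a number field, its rational points are potentially dense. We make no assertion about unirationality over the field of definition, since Lemma~\ref{lem:orbits} requires a unirational subvariety dominating $Z$.

\end{document}
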